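\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\hd}{\mathcal H^{d-1}}
\newcommand{\Lb}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\de}{\,\mathrm d}
\newcommand{\lp}{\mathsf p}
\newcommand{\lqq}{\mathsf q}
\newcommand{\lr}{\mathsf r}
\newcommand{\pb}{\mathsf b}
\newcommand{\pt}{\mathsf t}
\newcommand{\PP}{\mathsf P}
\newcommand{\be}{\mathbf e}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title[Lower semicontinuity is undecidable]{Lower semicontinuity of energies with surface discontinuities is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a free-discontinuity energy with an explicitly given surface density is lower semicontinuous. This holds in every dimension $d\ge2$ for energies of Griffith type in linear elasticity ($GSBD^p$), for their scalar analogues ($GSBV^p$), and for partitions into a fixed finite number of phases with polyhedral surface tensions. Thus $BV$-ellipticity and $BD$-ellipticity have no effective characterization. We also construct an elliptic density which is not jointly convex, so the classical sufficient condition of Ambrosio and Braides is not necessary. The proof encodes Post's correspondence problem in interfacial microstructures, and replaces linear calibrations by a Lipschitz function of the layer thicknesses.
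\end{abstract}
\maketitle

\section{Introduction}

Variational models of fracture and of phase boundaries lead to functionals of the form
\begin{equation}\label{eq:model}\tag{1}
\int_\Omega f(x,u,\nabla u)\de x+\int_{J_u}g(x,u^+,u^-,\nu_u)\de\hd ,
\end{equation}
where $J_u$ is the jump set of $u$, with normal $\nu_u$ and traces $u^\pm$. Integral representation theorems show that this form is forced by locality, lower semicontinuity, and growth conditions. They are known in $SBV^p$ \cite{BFLM} and in planar $SBD^p$ \cite{CFI}. {\sc Crismale, Friedrich, and Solombrino} \cite{CFS} proved such a theorem in any dimension for energies on $GSBD^p$ comparable to Griffith's energy. We refer to \cite{CFV,DMD,FPS2} for related work on linear growth and on homogenization. To complete the description of the class, one needs the converse: \emph{which densities occur}, that is, when is \eqref{eq:model} lower semicontinuous?

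For the surface term, this question has been studied since the work of {\sc Ambrosio and Braides} \cite{AB} on partitions. They showed that lower semicontinuity is equivalent to \emph{$BV$-ellipticity}: every flat interface must be minimal among all partitions with the same boundary values. The counterpart for piecewise rigid functions is \emph{$BD$-ellipticity}, introduced by {\sc Friedrich, Perugini, and Solombrino} \cite{FPS1}. Both conditions involve all possible competitors, and much effort has gone into finding conditions that can be verified. Subadditivity and convexity in the normal are necessary but not sufficient, see \cite{AB,Car}, and \cite{Mor} for further criteria. The standard sufficient conditions are \emph{biconvexity} and \emph{joint convexity} \cite{Amb,AB,AFP} and, in linear elasticity, \emph{symmetric joint convexity} \cite{FPS1}. They ask that flat interfaces be calibrated, as in the method of paired calibrations \cite{LM} and in convex relaxations of partition problems \cite{CCP}. Whether such a convexity condition is also necessary is a question going back to \cite{AB}. The answer is positive for a class of densities that are one-homogeneous in the jump \cite{EKM}. As far as we know, the general case has remained open.

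Here we show that the answer is negative, and that no other effective condition can take the place of convexity. Our main result (Theorem \ref{th:main}) converts each instance of Post's correspondence problem into a surface density whose energy is lower semicontinuous on $GSBD^p$ if and only if the instance has no solution. Hence lower semicontinuity is undecidable. The same holds for partitions into a fixed finite number of phases, where the density is just a finite list of rational polyhedral functions (Theorem \ref{th:part}). One particular instance gives an elliptic density on $58$ phases which is not jointly convex (Theorem \ref{th:jc}).

The proof has three steps.
\begin{itemize}
\item We design a pattern of interfaces inside a thin strip. A zigzag line cuts the strip into triangles, whose labels spell a sequence of indices. Three further lines cross the triangles with slopes determined by the labels. Their heights record the corresponding words as decimal numbers.
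\item We construct a density for which the pattern costs as much as a flat interface, up to a reward collected at its right end. The reward can be positive only if the indices solve the instance. The density is convex except for one pair of phases, so only the interfaces between these two require a new argument.
\item If there is no solution, we must exclude \emph{all} competitors, including those which perturb the pattern or deform it elastically. We regard the thicknesses of the phases in a vertical slice as a function of the horizontal variable, and compose it with a Lipschitz potential. This acts as a nonlinear calibration. Whether the potential vanishes at the initial state is the undecidable question, but its Lipschitz constant can be bounded in advance.
\end{itemize}
The encoding of words by affine contractions is classical in the theory of probabilistic automata \cite{Paz}. Computing with lines of prescribed slope is an idea from hybrid systems \cite{AMP} and signal machines \cite{DL}. The new point is to realize such a computation within an exact variational inequality. In spirit, the result is related to the non-locality of quasiconvexity \cite{Kri} and to the undecidability of inequalities between graph densities \cite{HN}.

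Section \ref{sec:main} contains the statements and Section \ref{sec:prel} the preliminaries. In Section \ref{sec:red} we construct the density and reduce the main theorem to two lemmas, proved in Sections \ref{sec:sol} and \ref{sec:unsol}. Section \ref{sec:part} treats partitions and $GSBV^p$, and Section \ref{sec:jc} treats joint convexity.

\section{The undecidability result}\label{sec:main}

Let $d\ge2$, $1<p<\infty$, and let $\Omega\subset\R^d$ be a bounded open set with Lipschitz boundary. We write $x=(x',x_d)$ and call $e_d$ the vertical direction. The sum and the maximum of the moduli of the entries of a vector or matrix are denoted by $|\cdot|_1$ and $|\cdot|_\infty$. The trace $u^+$ is taken on the side to which $\nu_u$ points, and $e(u)$ is the approximate symmetric gradient.

We call $g\colon\R^d\times\R^d\times\R^d\to[0,\infty)$ \emph{admissible} if:
\begin{itemize}
\item[(g$_1$)] $g$ is continuous, convex and positively one-homogeneous in its last variable, and $g(a,b,\nu)=g(b,a,-\nu)$;
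\item[(g$_2$)] $\alpha|\nu|\le g(a,b,\nu)\le\beta|\nu|$ for some $0<\alpha<\beta$;
\item[(g$_3$)] the graph of $g$ is a finite Boolean combination of sets given by polynomial inequalities with rational coefficients.
\end{itemize}
By (g$_3$), an admissible density is a finite object and can be the input of an algorithm. For $u\in GSBD^p(\Omega)$ and Borel sets $B\subset\Omega$ we set
\[
\F_g(u,B)=\int_B|e(u)|^p\de x+\int_{J_u\cap B}g(u^+,u^-,\nu_u)\de\hd .
\]
Lower semicontinuity always refers to convergence in measure. The functional $\F_g$ satisfies all the assumptions of \cite[Theorem 2.1]{CFS} except, possibly, lower semicontinuity.

An \emph{instance} $\PP$ of Post's correspondence problem is a list of pairs $(w_j^1,w_j^2)$, $j=1,\dots,n$, of nonempty words over a two-letter alphabet. A \emph{solution} is a nonempty finite sequence of indices along which the concatenations of the words $w_j^1$ and of the words $w_j^2$ agree. We assume $w_j^1\ne w_j^2$ for all $j$, since otherwise there is a trivial solution.

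\begin{theorem}[Undecidability in $GSBD^p$]\label{th:main}
Let $d\ge2$. There is an algorithm which assigns to every instance $\PP$ with $n$ pairs an admissible density $g$ such that, for all $p$ and $\Omega$ as above and with $N=32n+26$, the following holds.
\begin{itemize}
\item[(i)] If $\PP$ has no solution, then $\F_g(\cdot,A)$ is lower semicontinuous on $GSBD^p(\Omega)$ for every open set $A\subset\Omega$.
\item[(ii)] If $\PP$ has a solution, then $\F_g(\cdot,\Omega)$ is not lower semicontinuous, not even on the piecewise constant functions with values in $\{e_d,2e_d,\dots,Ne_d\}$.
\end{itemize}
Consequently, no algorithm decides for admissible $g$ whether $\F_g(\cdot,\Omega)$ is lower semicontinuous on $GSBD^p(\Omega)$.
\end{theorem}

A \emph{polyhedral density on $N$ phases} is a family $g(i,j,\nu)=g(j,i,-\nu)$, with $i\ne j$ in $\{1,\dots,N\}$, such that each $g(i,j,\cdot)$ is the maximum of finitely many rational linear forms and is positive on $\R^d\setminus\{0\}$.

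\begin{theorem}[Partitions and $GSBV^p$]\label{th:part}
There is $N_0\in\mathbb N$ such that, for every $d\ge2$, no algorithm decides whether a polyhedral density on $N_0$ phases is $BV$-elliptic. Likewise, no algorithm decides whether $\int_\Omega|\nabla v|^p\de x+\int_{J_v}g(v^+,v^-,\nu_v)\de\hd$ is lower semicontinuous on $GSBV^p(\Omega;\R)$, for densities $g$ on $\R\times\R\times\R^d$ satisfying {\rm(g$_1$)--(g$_3$)}.
\end{theorem}

A density is \emph{jointly convex} on a set of values if
\begin{equation}\label{eq:jc}
g(a,b,\nu)=\sup\nolimits_h\big(G_h(a)-G_h(b)\big)\cdot\nu\qquad\text{for }a\neq b,
\end{equation}
for some family of $\R^d$-valued maps $G_h$ on this set. Biconvexity and symmetric joint convexity correspond to linear maps and to gradient fields $G_h$, respectively.

\begin{theorem}[Joint convexity is not necessary]\label{th:jc}
For every $d\ge2$ there is an admissible $g$ such that $\F_g$ is lower semicontinuous on $GSBD^p(\Omega)$, and the restriction of $g$ to a set of $58$ values is a $BV$-elliptic polyhedral density which is not jointly convex.
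\end{theorem}

\begin{remark}
(i) For densities satisfying (g$_1$)--(g$_2$), $BD$-ellipticity is equivalent to lower semicontinuity on piecewise rigid functions \cite{FPS1}. These lie between the two classes in Theorem \ref{th:main}. So $BD$-ellipticity is undecidable, and it does not imply symmetric joint convexity.

(ii) The instances without solution are not recursively enumerable. Hence no recursively enumerable list of decidable sufficient conditions covers all lower semicontinuous admissible densities.

(iii) The assumption $d\ge2$ is needed: for partitions of an interval, lower semicontinuity reduces to finitely many triangle inequalities.

(iv) Our densities depend on both traces, as in \cite{AB,CFS}. We make no claim about densities depending only on $u^+-u^-$ and $\nu_u$, or about quasiconvexity of bulk densities.
\end{remark}

\section{Preliminaries}\label{sec:prel}

\subsection{$GSBD^p$ functions}
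We use three facts about $u\in GSBD^p(\Omega)$; see \cite{DM} for the definition of the space.

\emph{Slicing} \cite[Theorems 5.2, 8.1, 9.1]{DM}. Orient $\nu_u$ so that $(\nu_u)_d\ge0$. For a.e.\ $x'$, the vertical line through $x'$ meets $J_u$ in finitely many points, and $(\nu_u)_d>0$ at these points. Elsewhere $u_d(x',\cdot)$ is locally absolutely continuous with derivative $e(u)_{dd}$. Its limits from above and from below at those points are $u_d^+$ and $u_d^-$. With $\pi(x)=x'$, the area formula gives, for bounded Borel functions $\phi$,
\begin{equation}\label{eq:area}
\pi_\#\big(\phi\,(\nu_u)_d\,\hd\llcorner J_u\big)=\Big(\sum\nolimits_{x\in J_u,\ \pi(x)=x'}\phi(x)\Big)\Lb^{d-1}.
\end{equation}

\emph{Closure} \cite[Theorem 1.1]{CC}. If $u_h\to u$ in measure and $\|e(u_h)\|_{L^p}+\hd(J_{u_h})$ is bounded, then $e(u_h)\rightharpoonup e(u)$ in $L^p$.

\emph{Integration by parts} \cite[Section 5]{FPS1}. Let $\mathcal G$ be the set of gradient fields $G\in C^1(\R^d;\R^d)$ with $G$ and $\nabla G$ bounded. For $G\in\mathcal G$ we have, in distributions,
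\begin{equation}\label{eq:div}
\operatorname{div}\big(G(u)\big)=\nabla G(u):e(u)\,\Lb^d+\big(G(u^+)-G(u^-)\big)\cdot\nu_u\,\hd\llcorner J_u .
\end{equation}

We also need a representation of the kind used in \cite{FPS1}.

\begin{lemma}\label{le:sup}
Let $\delta\colon\R^d\to[0,\infty)$ be continuous. For $a\ne b$ and all $\nu$,
\[
(\delta(a)+\delta(b))|\nu|_\infty=\sup\big\{(G(a)-G(b))\cdot\nu\colon G\in\mathcal G,\ |G|_1\le\delta\text{ on }\R^d\big\}.
\]
\end{lemma}

\begin{proof}
The inequality ``$\ge$'' is clear. Choose $\xi$ with $|\xi|_1=1$ and $\xi\cdot\nu=|\nu|_\infty$. Given $0<t<\delta(a)$, take a smooth $\eta$ with $0\le\eta\le t=\eta(a)$, supported in a small closed ball around $a$ on which $\delta>t$. Let $G$ be the gradient of $y\mapsto\epsilon\,\eta(y)\sin(\xi\cdot(y-a)/\epsilon)$. Then $G(a)=t\xi$, and $|G|_1\le\delta$ for small $\epsilon$. Add the analogous field at $b$, with $-\xi$ in place of $\xi$ and with disjoint support. If $\delta$ vanishes at one of the two points, omit the corresponding field.
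\end{proof}

\subsection{Encoding of the correspondence problem}
The existence of a solution is undecidable \cite{Post}. It remains so for instances with a fixed number $n_0$ of pairs, as one sees by applying the standard reduction \cite[Section 8.5]{HU} to a universal Turing machine.

Fix $\PP$, and take the digits $2$ and $4$ as its alphabet. Let $|w|$ be the length of a word and $\langle w\rangle$ the integer with decimal digits $w$. Put $m=1+\max\{|w_j^1|,|w_j^2|\colon j\le n\}$, and let $w_j^3$ consist of $m$ digits $8$. We introduce \emph{lower labels} $\lp_0,\lp_*,\lp_j^\epsilon$ and \emph{upper labels} $\lqq_0,\lqq_j^\epsilon$, where $1\le j\le n$ and $\epsilon\in\{0,1\}$. They are joined by the \emph{arrows}
\[
\lp_0\to\lqq_0,\qquad \lqq_0\to\lp_j^0,\qquad \lp_j^\epsilon\to\lqq_j^\epsilon,\qquad \lqq_j^\epsilon\to\lp_{j'}^{1-\epsilon},\qquad \lqq_j^\epsilon\to\lp_*\qquad(1\le j,j'\le n).
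\]
The index $\epsilon$ ensures that no two labels are joined in both directions. For $k=1,2,3$ we define
\begin{gather*}
\lambda_k(\lp_0)=\lambda_k(\lp_*)=\frac1{k+1},\qquad \lambda_k(\lqq_0)=\frac1{k+10},\\
\lambda_k(\lp_j^\epsilon)=\frac1{\langle w_j^k\rangle+1},\qquad \lambda_k(\lqq_j^\epsilon)=\frac{\langle w_j^k\rangle+1}{10^{|w_j^k|}} .
\end{gather*}
For each label $\lr$ the three ratios lie in $(0,1)$. They are distinct, since each of the last two formulas determines the word. Hence the \emph{slopes}
\[
s_k(\lr)=\pm\frac{1-\lambda_k(\lr)}{1+\lambda_k(\lr)}\qquad(+\text{ for lower labels},\ -\text{ for upper labels})
\]
are distinct for $k=1,2,3$ and satisfy $0<|s_k(\lr)|<1$. For $(z,\ell)\in\R^3\times\R$ we let $T_\lr(z,\ell)=(\tilde z,\ell)$, where
\begin{equation}\label{eq:T}
\ell-\tilde z_k=\lambda_k(\lr)(\ell-z_k)\ \text{ for lower }\lr,\qquad \tilde z_k=\lambda_k(\lr)z_k\ \text{ for upper }\lr .
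\end{equation}
These linear maps do not increase $|\cdot|_\infty$. Finally, the \emph{reward} is
\[
R(z,\ell)=\tfrac89\ell-z_3-|z_1-z_2| .
\]

\begin{lemma}\label{le:code}
Let $\lqq_0\to\lr_1\to\dots\to\lr_{2K}\to\lp_*$ be a chain of arrows, and let $j_l$ be the index $j$ of $\lr_{2l-1}$ and $\lr_{2l}$. For $z\in[0,1]^3$ let $(\tilde z,1)=T_{\lr_{2K}}\cdots T_{\lr_1}T_{\lqq_0}(z,1)$. If $(j_K,\dots,j_1)$ is not a solution, then $R(\tilde z,1)\le0$. If it is a solution and $z=\frac1{13}(11,12,12)$, then $R(\tilde z,1)>0$.
\end{lemma}

\begin{proof}
For $\ell=1$, the map $T_{\lqq_j^\epsilon}T_{\lp_j^\epsilon}$ acts by
\begin{equation}\label{eq:prepend}
z_k\mapsto10^{-|w_j^k|}\big(\langle w_j^k\rangle+z_k\big).
\end{equation}
That is, it prepends $w_j^k$ to the decimal expansion of $z_k$. Also $T_{\lqq_0}$ maps $[0,1]^3$ into $[0,\frac1{10})^3$. So $\tilde z_k$ has an expansion beginning with $w_{j_K}^k\cdots w_{j_1}^k0$, and $0<\frac89-\tilde z_3<10^{-mK}$. If the concatenations for $k=1$ and $k=2$ differ, the two expansions first differ at a position not exceeding $mK$. The digits there belong to $\{0,2,4\}$, so $|\tilde z_1-\tilde z_2|\ge10^{-mK}$. If the concatenations agree and $z_1/11=z_2/12$, then $\tilde z_1=\tilde z_2$.
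\end{proof}

\section{The reduction}\label{sec:red}

We call a constant \emph{effective} if an upper bound for it can be computed from $\PP$, without knowing whether $\PP$ has a solution. The letter $C$ denotes effective constants which do not depend on the parameter $M$ introduced below.

\subsection{Phases and types}
The set $Z$ of \emph{phases} consists of a bottom phase $\pb$, a top phase $\pt$, and all pairs $(\lr,S)$ of a label $\lr$ and a set $S\subset\{1,2,3\}$. One should think of $S$ as the set of lines lying below a given point. There are $N=8(4n+3)+2=32n+26$ phases.

A \emph{type} is an ordered pair $\sigma=(\sigma^-,\sigma^+)$ of phases from the following list, together with a slope $s_\sigma$. It stands for an interface with $\sigma^-$ below and $\sigma^+$ above. Here $\lp$ is a lower label, $\lqq$ an upper label, and $\lr$ any label.
\begin{itemize}
\item[(T$_1$)] $(\pb,(\lp,\emptyset))$ and $((\lqq,\{1,2,3\}),\pt)$, with slope $0$.
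\item[(T$_2$)] $((\lr,S),(\lr,S\cup\{k\}))$ for $k\notin S$, with slope $s_k(\lr)$.
\item[(T$_3$)] $((\lp,S),(\lqq,S))$, with slope $1$ if $\lqq\to\lp$, and with slope $-1$ if $\lp\to\lqq$.
\item[(T$_4$)] $((\lp_0,S),\pt)$ with slope $1$, and $((\lp_*,S),\pt)$ with slope $-1$.
\end{itemize}
The types are the edges of an acyclic directed graph on $Z$. We identify $Z$ with $\{1,\dots,N\}$ in such a way that $\sigma^-<\sigma^+$ for every type, $\pb=1$, and $\pt=N$. We assign the cost $\gamma_\sigma=\gamma(S)$ to the types $((\lp_*,S),(\lqq,S))$, where
\[
\gamma(S)=|1_S(1)-1_S(2)|+\tfrac19-1_S(3)\in(-1,2),
\]
and the cost $\gamma_\sigma=0$ to all other types. For $z\in[0,\ell]^3$ we have
\begin{equation}\label{eq:reward}
\int_0^\ell\gamma(\{k\colon z_k<t\})\de t=-R(z,\ell).
\end{equation}
With $(\be_i)_i$ the standard basis of $\R^N$, we put
\[
n_\sigma=e_d-s_\sigma e_1\in\R^d,\qquad \xi_\sigma=(\be_{\sigma^+}-\be_{\sigma^-})\otimes(-s_\sigma,1)\in\R^{N\times2}.
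\]

\subsection{The density}
Let $M\ge2N$ be an integer. For $\xi\in\R^{N\times2}$ define
\begin{equation}\label{eq:psi}
\psi(\xi)=\inf_{\tau\ge0}\Big\{\sum\nolimits_\sigma\tau_\sigma\gamma_\sigma+M\Big|\xi-\sum\nolimits_\sigma\tau_\sigma\xi_\sigma\Big|_1\Big\}.
\end{equation}
Since $\sum_ii\,(\xi_\sigma)_{i2}\ge1$, we have $|\tau|_1\le N|\sum_\sigma\tau_\sigma\xi_\sigma|_1$ for $\tau\ge0$. Therefore
\begin{equation}\label{eq:psibd}
-2N|\xi|_1\le\psi(\xi)\le M|\xi|_1,\qquad \psi(\xi_\sigma)\le\gamma_\sigma .
\end{equation}
By linear programming duality, $\psi$ is the maximum of finitely many rational linear forms, which can be computed.

The phase $i$ is represented by the value $ie_d$ and by the open \emph{cell}
\[
D_i=\{a\in\R^d\colon|a_1|<\tfrac14,\ |a_d-i|<\tfrac14\}.
\]
The function $\delta(a)=\min\{1,\,4\min_{i\in Z}\max\{|a_1|,|a_d-i|\}\}$ vanishes at the points $ie_d$ and equals $1$ outside the cells.

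Fix $\chi\in C^2(\R;[0,1])$, piecewise polynomial over $\mathbb Q$, with $\chi=1$ on $[-\frac13,\frac13]$ and $\chi=0$ outside $(-\frac23,\frac23)$. Let $\chi_i=\chi(\cdot-i)$. Let $\zeta$ be the odd function with $\zeta(t)=t$ on $[0,1]$ and $\zeta(t)=3-3/t+1/t^2$ for $t\ge1$. It is $C^2$, bounded together with its first two derivatives, and $\zeta'>0$. The fields
\[
G_{i1}(a)=\zeta'(a_1)\chi_i(a_d)\,e_1+\zeta(a_1)\chi_i'(a_d)\,e_d,\qquad G_{i2}(a)=\chi_i(a_d)\,e_d
\]
belong to $\mathcal G$. Define $\Xi(a,b,\nu)\in\R^{N\times2}$ and a scalar $\Lambda(a,b,\nu)$ by
\[
\Xi_{il}=\big(G_{il}(a)-G_{il}(b)\big)\cdot\nu,\qquad \Lambda=2\sum\nolimits_ii\,\Xi_{i2}=2\big(\varrho(a_d)-\varrho(b_d)\big)\nu_d,
\]
where $\varrho=\sum_ii\chi_i$. With $\hat\nu=(\nu_1,\nu_d)$, we have $|\Xi|_1\le C|\hat\nu|_1$ and
\begin{equation}\label{eq:cells}
\Xi=(\be_j-\be_i)\otimes\hat\nu,\qquad\Lambda=2(j-i)\nu_d\qquad\text{if }a\in D_j,\ b\in D_i .
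\end{equation}
We can now define the density:
\begin{align}
g_0&=\max\big\{\Lambda+\psi(\Xi)+M(\delta(a)+\delta(b))|\nu|_\infty,\ |\nu|_\infty\big\},\notag\\
g&=\begin{cases}\max\{g_0,\Lambda\}&\text{if }(a,b)\in(D_\pt\times D_\pb)\cup(D_\pb\times D_\pt),\\ g_0&\text{otherwise.}\end{cases}\label{eq:g}
\end{align}
If $a$ or $b$ lies outside the cells, then $g_0\ge\Lambda$ by \eqref{eq:psibd}, provided $M\ge C$. For such $M$ the function $g$ is continuous, hence admissible. By \eqref{eq:psibd} and \eqref{eq:cells}, and since $|n_\sigma|_\infty=1$ and $\gamma_\sigma>-1$,
\begin{equation}\label{eq:values}
g(\sigma^+e_d,\sigma^-e_d,n_\sigma)\le2(\sigma^+-\sigma^-)+\gamma_\sigma,\qquad g(Ne_d,e_d,e_d)\ge2(N-1).
\end{equation}

\subsection{Proof of the main result}
The two cases of the theorem are covered by the following lemmas.

\begin{lemma}\label{le:sol}
If $\PP$ has a solution, then assertion {\rm(ii)} of Theorem \ref{th:main} holds.
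\end{lemma}

\begin{lemma}\label{le:unsol}
There is an effective constant $M_*$ with the following property. Suppose that $\PP$ has no solution and $M\ge M_*$. Let $A\subset\Omega$ be open, and let $u_h,u\in GSBD^p(\Omega)$ be such that $u_h\to u$ in measure and $\sup_h\|e(u_h)\|_{L^p(A)}<\infty$. Then
\[
\int_{J_u\cap A}g(u^+,u^-,\nu_u)\de\hd\le\liminf_{h\to\infty}\int_{J_{u_h}\cap A}g(u_h^+,u_h^-,\nu_{u_h})\de\hd .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Compute an integer $M\ge\max\{M_*,2N\}$ for which $g$ is continuous, and output \eqref{eq:g}. Assertion (ii) is Lemma \ref{le:sol}. Assertion (i) follows from Lemma \ref{le:unsol}, the closure property, and the convexity of the bulk term. An algorithm deciding lower semicontinuity would therefore decide the correspondence problem.
\end{proof}

In the rest of this section we show that the convexification in \eqref{eq:psi} creates no cheap interfaces, except possibly between $\pb$ and $\pt$.

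\begin{lemma}\label{le:short}
There is $\kappa>0$, with $1/\kappa$ effective, such that
\begin{equation}\label{eq:short}
\Big|(\be_j-\be_i)\otimes v-\sum\nolimits_\sigma\tau_\sigma\xi_\sigma\Big|_1\ge\kappa\big(|v|_1+|\tau|_1\big)
\end{equation}
whenever $i\ne j$, $(i,j)\ne(\pb,\pt)$, $v\in\R\times[0,\infty)$, $\tau\ge0$, and $\tau_{(i,j)}=0$ if $(i,j)$ is a type.
\end{lemma}

\begin{proof}
The best $\kappa$ is the minimum of a piecewise linear function on a finite union of rational polytopes, and so can be computed. It remains to show that the left-hand side vanishes only for $(v,\tau)=0$. Suppose that it vanishes.

The second column says that $\tau$ is a flow of value $v_2$ from $i$ to $j$ in our acyclic graph. If $v_2=0$, then $\tau=0$ and $v=0$. Otherwise, normalize $v=(-s,1)$. Then $\tau_\sigma$ is the probability that a certain random path from $i$ to $j$ uses the edge $\sigma$. This path has at least two edges. Summing the first column over a set $E\subset Z$ gives
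\begin{equation}\label{eq:balance}
\mathbb E\Big[\sum\nolimits_{\sigma\text{ enters }E}s_\sigma-\sum\nolimits_{\sigma\text{ leaves }E}s_\sigma\Big]=s\big(1_E(j)-1_E(i)\big),
\end{equation}
where the sums run over the edges of the path. Let $E_\lr$ be the set of phases with label $\lr$, and let $E_k=\{(\lr,S)\colon k\in S\}\cup\{\pt\}$. No edge leaves $E_k$. We reach a contradiction in each of the possible cases.

\emph{Case 1: $i$ and $j$ have the same label $\lr$.} The path stays in $E_\lr$ and adds two fixed elements $k\ne l$ to $S$. Applying \eqref{eq:balance} to $E_k$ and $E_l$ gives $s_k(\lr)=s=s_l(\lr)$, which is false.

\emph{Case 2: $i=\pb$ and $j$ has a lower label $\lr$, or $j=\pt$ and $i$ has an upper label $\lr$.} Taking $E=\{\pb\}$, respectively $E=\{\pt\}$, gives $s=0$. The path adds a fixed element $k$ through an edge (T$_2$) with label $\lr$. So $s=s_k(\lr)\ne0$.

\emph{Case 3: $i=\pb$ and $j$ has an upper label.} If the path visits $E_\lp$ for a lower label $\lp$, it enters with slope $0$. It leaves with slope $\pm1$, the sign depending only on $\lp$. By \eqref{eq:balance} such a visit has probability zero. But every path visits some $E_\lp$.

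\emph{Case 4: $i$ has a lower label $\lp$, and $j$ has an upper label or $j=\pt$.} If $j=\pt$, the argument of Case 3 shows that no upper label is visited. In both situations the path thus consists of edges (T$_2$) and exactly one edge leaving $E_\lp$, whose slope $\pm1$ is fixed. Taking $E=E_\lp$ gives $|s|=1$. For some $k$, the path enters $E_k$ through an edge (T$_2$) with positive probability. Taking $E=E_k$ gives $|s|<1$.
\end{proof}

Consider a triple $(a,b,\nu)$ with $\nu_d\ge0$. We call it
\begin{itemize}
\item \emph{regular} of type $\sigma$ if $b\in D_{\sigma^-}$ and $a\in D_{\sigma^+}$, and then set $\hat\gamma=\gamma_\sigma$ and $\err=|\nu_1+s_\sigma\nu_d|$;
\item \emph{neutral} if $a$ and $b$ lie in the same cell, or if $b\in D_\pb$ and $a\in D_\pt$, and then set $\hat\gamma=\err=0$;
\item \emph{irregular} otherwise, and then set $\hat\gamma=0$ and $\err=|\hat\nu|_1$.
\end{itemize}

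\begin{lemma}\label{le:point}
Let $M_0\ge1$. If $M\ge CM_0$, then $g\ge\Lambda+\hat\gamma\,\nu_d+M_0\err$ at all triples with $\nu_d\ge0$.
\end{lemma}

\begin{proof}
For neutral triples this follows from \eqref{eq:cells} and \eqref{eq:g}. If $a$ or $b$ lies outside the cells, then \eqref{eq:psibd} gives $g-\Lambda\ge(M/2-C)|\hat\nu|_1$. In the remaining cases $b\in D_i$, $a\in D_j$, and $g-\Lambda\ge\psi((\be_j-\be_i)\otimes\hat\nu)$. We may assume $M\kappa\ge M_0+2$. If the triple is irregular, \eqref{eq:short} and $|\gamma_\sigma|\le2$ give $g-\Lambda\ge M\kappa|\hat\nu|_1$.

Suppose that it is regular of type $\sigma=(i,j)$. Given $\tau\ge0$, let $\tau'$ be obtained by setting the component $\tau_\sigma$ to zero, and let $v=\hat\nu-\tau_\sigma(-s_\sigma,1)$. Apply \eqref{eq:short} to $(i,j,v,\tau')$ or to $(j,i,-v,\tau')$, according to the sign of $v_2$. The expression in \eqref{eq:psi} is then at least
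\[
\gamma_\sigma\tau_\sigma+M\kappa|v|_1\ge\gamma_\sigma\nu_d+(M\kappa-2)|v|_1 .
\]
Finally, $|v|_1\ge|v_1+s_\sigma v_2|=\err$, because $|s_\sigma|\le1$.
\end{proof}

\section{The solvable case}\label{sec:sol}

We first describe the pattern, in the plane of the variables $(x_1,x_d)$. Let
\[
\lr_0=\lp_0\to\lr_1=\lqq_0\to\lr_2\to\dots\to\lr_{2K+2}=\lp_*
\]
be a chain of arrows. The triangle $\Delta_i$ has vertices $(i,0)$, $(i+1,1)$, $(i+2,0)$ if $i$ is even, and $(i,1)$, $(i+1,0)$, $(i+2,1)$ if $i$ is odd. The triangles $\Delta_0,\dots,\Delta_{2K+2}$ tile a trapezoid of height $1$ and base length $T=2K+4$.

Choose three heights in $(0,1)$ on the left side of $\Delta_0$. From each of them, draw a broken line to the right; the $k$-th line has slope $s_k(\lr_i)$ inside $\Delta_i$. If it enters $\Delta_i$ at height $z_k$, it leaves through the right side at the height $\tilde z_k\in(0,1)$ given by \eqref{eq:T} with $\ell=1$. Indeed, the chord between these two points has slope $(\tilde z_k-z_k)/(2-z_k-\tilde z_k)$ for even $i$ and $(\tilde z_k-z_k)/(z_k+\tilde z_k)$ for odd $i$, and this equals $s_k(\lr_i)$.

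The $k$-th chord splits $\Delta_i$ into a lower and an upper part. We give a point of $\Delta_i$ the phase $(\lr_i,S)$, where $S$ is the set of those $k$ for which it lies in the upper part. Outside the trapezoid we put $\pb$ where $x_d<0$ and $\pt$ where $x_d>0$. The three slopes in each triangle are distinct. Hence, up to finitely many points, every interface over $(0,T)$ belongs to one of the types and has the prescribed slope.

Let $\tau_\sigma$ be the total horizontal length of the interfaces of type $\sigma$. Let $z^*$ collect the heights at which the lines enter the last triangle. The normal integrates to zero over the boundary of a polygon. This and \eqref{eq:reward} give
\begin{equation}\label{eq:lens}
\sum\nolimits_\sigma\tau_\sigma\xi_\sigma=T(\be_\pt-\be_\pb)\otimes(0,1),\qquad \sum\nolimits_\sigma\tau_\sigma\gamma_\sigma=-R(z^*,1).
\end{equation}
In particular, $\sum_\sigma\tau_\sigma(\sigma^+-\sigma^-)=(N-1)T$. So by \eqref{eq:values},
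\begin{equation}\label{eq:gain}
\sum\nolimits_\sigma\tau_\sigma\,g(\sigma^+e_d,\sigma^-e_d,n_\sigma)\le T\,g(Ne_d,e_d,e_d)-R(z^*,1).
\end{equation}

\begin{proof}[Proof of Lemma \ref{le:sol}]
Take the chain given by a solution, read backwards, and the initial heights $\frac1{13}(9,10,9)$. The lines leave $\Delta_0$ at the heights $\frac1{13}(11,12,12)$, so $R(z^*,1)>0$ by Lemma \ref{le:code}.

After a translation, $[0,r]^{d-1}\times\{0\}\subset\Omega$ for some $r>0$. Let $u=Ne_d$ for $x_d>0$ and $u=e_d$ for $x_d<0$. Over $(0,r)^{d-1}$, replace $u$ by $h$ consecutive copies of the pattern, scaled by $r/(hT)$ and independent of $x_2,\dots,x_{d-1}$, with value $ie_d$ in phase $i$. The resulting functions $u_h$ converge to $u$ in measure. For $d\ge3$ this creates additional lateral interfaces, of area $O(1/h)$. By \eqref{eq:gain},
\[
\limsup_{h\to\infty}\F_g(u_h,\Omega)\le\F_g(u,\Omega)-r^{d-1}R(z^*,1)/T<\F_g(u,\Omega).\qedhere
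\]
\end{proof}

\section{The unsolvable case}\label{sec:unsol}

Throughout this section, $\PP$ has no solution.

\subsection{The potential}
Let $Z^\circ=Z\setminus\{\pb,\pt\}$. A \emph{stack} $\omega$ is a path from $\pb$ to $\pt$ in the graph of types. It has one of the two forms
\begin{align}
&\pb,\ (\lp,\emptyset),\ \dots,\ (\lp,S),\ (\lqq,S),\ \dots,\ (\lqq,\{1,2,3\}),\ \pt,\label{eq:st1}\\
&\pb,\ (\lp,\emptyset),\ \dots,\ (\lp,S),\ \pt\qquad\text{with }\lp\in\{\lp_0,\lp_*\}.\label{eq:st2}
\end{align}
The possible thicknesses of its layers form the cone
\[
K_\omega=\{\theta\in[0,\infty)^{Z^\circ}\colon\theta_i=0\text{ for }i\notin\omega\}.
\]
If all interfaces have the prescribed slopes, the thicknesses change at the rate $F_\omega$ and cost accumulates at the rate $\gamma_\omega$, where
\[
F_\omega=\sum\nolimits_{\sigma\in\omega}F_\sigma,\qquad F_\sigma=s_\sigma(\be_{\sigma^-}-\be_{\sigma^+})\big|_{Z^\circ},\qquad \gamma_\omega=\sum\nolimits_{\sigma\in\omega}\gamma_\sigma .
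\]

\begin{lemma}\label{le:pot}
There is $V\colon\R^{Z^\circ}\to\R$ with $V(0)=0$ and with an effective Lipschitz constant, such that for every stack $\omega$ and every $\theta$ in the relative interior of $K_\omega$,
\begin{equation}\label{eq:pot}
V(\theta+tF_\omega)\le V(\theta)+t\gamma_\omega\qquad\text{for all small }t>0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1 (The best future reward).} For a label $\lr$ and $y\in\R^4$, let $\W_\lr(y)$ be the supremum of $0$ and of the numbers $R(T_{\lr_l}\cdots T_{\lr_1}y)$, taken over all chains $\lr\to\lr_1\to\dots\to\lr_l\to\lp_*$ with $l\ge0$. In particular, $\W_{\lp_*}=0$. Each $\W_\lr$ is positively one-homogeneous and $4$-Lipschitz for $|\cdot|_\infty$. By definition,
\begin{equation}\label{eq:bellman}
\W_\lr\ge\W_{\lr'}\circ T_{\lr'}\ \text{ if }\lr\to\lr',\qquad \W_\lr\ge R\ \text{ if }\lr\to\lp_* .
\end{equation}
Since $\PP$ has no solution, Lemma \ref{le:code} gives
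\begin{equation}\label{eq:start}
\W_{\lp_0}(z,\ell)=0\qquad\text{for }\ell\ge0,\ z\in[0,\ell]^3 .
\end{equation}

\emph{Step 2 (Conserved quantities).} Let $\omega$ have the form \eqref{eq:st1}, and let $\varsigma=\pm1$ be the slope of its edge (T$_3$). For $\theta\in K_\omega$ put $\ell=\sum_i\theta_i$, $h=\sum_{S'}\theta_{(\lp,S')}$, and
\begin{equation}\label{eq:z}
z_k=h+\frac{\sum_{S'\not\ni k}\theta_{(\lqq,S')}}{1-\varsigma s_k(\lqq)}-\frac{\sum_{S'\ni k}\theta_{(\lp,S')}}{1-\varsigma s_k(\lp)},\qquad y=(z,\ell).
\end{equation}
Geometrically, $h$ is the height of the zigzag, and $z_k$ is the height at which the $k$-th line would meet it.

We use a dot for the derivative in the direction $F_\omega$. The total thickness of a block of consecutive layers changes at a rate equal to its upper slope minus its lower slope. Hence $\dot\ell=0$ and $\dot h=\varsigma$. If $k\notin S$, the second sum in \eqref{eq:z} vanishes on $K_\omega$, and the first has derivative $s_k(\lqq)-\varsigma$. If $k\in S$, the first sum vanishes, and the second has derivative $\varsigma-s_k(\lp)$. In both cases $\dot z_k=0$. Moreover, in the relative interior of $K_\omega$,
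\begin{equation}\label{eq:order}
z_k<h\ \text{ for }k\in S,\qquad z_k>h\ \text{ for }k\notin S .
\end{equation}

Suppose next that $\theta\ge0$ is supported on the phases of a single label $\lr$, and put $X_k=\sum_{S'\not\ni k}\theta_{(\lr,S')}\in[0,\ell]$. Then \eqref{eq:z} reads
\[
\ell-z_k=\frac{\ell-X_k}{1-\varsigma s_k(\lr)}\ \text{ for lower }\lr,\qquad z_k=\frac{X_k}{1-\varsigma s_k(\lr)}\ \text{ for upper }\lr .
\]
Let $y^{\rm out}(\theta)$ be the resulting vector $y$ for the sign $\varsigma$ of the arrows leaving $\lr$. This sign is $-1$ for lower labels and $1$ for upper labels. Let $y^{\rm in}(\theta)$ be the vector obtained with the opposite sign. We have $\lambda_k=(1-|s_k|)/(1+|s_k|)$, and $s_k$ is positive for lower and negative for upper labels. Therefore
\begin{equation}\label{eq:inout}
T_\lr\,y^{\rm in}=y^{\rm out},\qquad z^{\rm out}\in[0,\ell]^3 .
\end{equation}

\emph{Step 3 (Definition on each cone).} Choose an effective $L\ge1$ such that $4|y|_\infty\le L\ell$ on all cones of the form \eqref{eq:st1}. For such a stack, let $\lr\to\lr'$ be the arrow joining its two labels, and let $\ell'=\sum_{S'}\theta_{(\lr',S')}$. Thus $\ell'=h$ if $\varsigma=1$, and $\ell'=\ell-h$ if $\varsigma=-1$. In both cases $\ell'$ has derivative $1$. On $K_\omega$ we define
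\[
V=\max\big\{V',\ \W_\lr(y)-L\ell'\big\},\qquad
V'=\begin{cases}\W_{\lr'}(T_{\lr'}y)&\text{if }\lr'\ne\lp_*,\\[2pt] -\int_h^\ell\gamma(\{k\colon z_k<t\})\de t&\text{if }\lr'=\lp_* .\end{cases}
\]
For stacks of the form \eqref{eq:st2}, we set $V=0$ on $K_\omega$. On each cone, $V$ has an effective Lipschitz constant.

In the relative interior of $K_\omega$, the term $\W_\lr(y)-L\ell'$ has derivative $-L\le\gamma_\omega$. The term $V'$ has derivative $0=\gamma_\omega$ if $\lr'\ne\lp_*$. If $\lr'=\lp_*$, it has derivative $\gamma(S)=\gamma_\omega$, by \eqref{eq:order}. This proves \eqref{eq:pot} for stacks \eqref{eq:st1}. For stacks \eqref{eq:st2} it is trivial, as $\gamma_\omega=0$.

\emph{Step 4 (Gluing).} We check that the definitions agree on the intersections of the cones. All of them give $V(0)=0$. If $\theta$ charges two labels, these determine the arrow, and the formula depends only on the arrow. If $\theta$ charges a single label $\bar\lr$, we claim that every definition gives $V(\theta)=\W_{\bar\lr}(y^{\rm out}(\theta))$.
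\begin{itemize}
\item If $\bar\lr=\lr$, then $\ell'=0$ and $y=y^{\rm out}$. We have $V'\le\W_\lr(y)$ by \eqref{eq:bellman}. For $\lr'=\lp_*$ we use here that $h=0$, so that $V'=R(y)$ by \eqref{eq:reward} and \eqref{eq:inout}.
\item If $\bar\lr=\lr'$, then $\ell'=\ell$ and $y=y^{\rm in}$. The second term in the maximum is nonpositive, and $V'=\W_{\lr'}(y^{\rm out})\ge0$. For $\lr'\ne\lp_*$ this is \eqref{eq:inout}. For $\lr'=\lp_*$ both sides vanish, since $h=\ell$.
\item For stacks \eqref{eq:st2}, the claim follows from $\W_{\lp_*}=0$, \eqref{eq:start}, and \eqref{eq:inout}.
\end{itemize}
So $V$ is well defined on the union of the cones. If $\theta\in K_\omega$ and $\theta'\in K_{\omega'}$, their componentwise minimum $\theta''$ lies in both cones, and $|\theta-\theta''|_1+|\theta''-\theta'|_1=|\theta-\theta'|_1$. Hence $V$ is Lipschitz on the union, with the same constant for $|\cdot|_1$. We extend it to $\R^{Z^\circ}$ preserving this constant.
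\end{proof}

\subsection{A lower bound for arbitrary competitors}
We now use $V$ as a calibration.

\begin{lemma}\label{le:key}
There is an effective $M_*$ such that the following holds for $M\ge M_*$. Let $u\in GSBD^p(\Omega)$, and let $U\times I\subset\subset\Omega$ be an open box with $U\subset\R^{d-1}$. For a.e.\ $y_0<y_1$ in $I$ put $Q=U\times(y_0,y_1)$ and
\[
\varepsilon(x')=\int_{y_0}^{y_1}|e(u)|\de x_d+1_{\{u(x',y_0)\notin D_\pb\}}+1_{\{u(x',y_1)\notin D_\pt\}} .
\]
Then, for every nonnegative $\varphi\in C_c^1(U)$,
\begin{multline}\label{eq:key}
\int_{J_u\cap Q}\varphi(x')\,g(u^+,u^-,\nu_u)\de\hd\ge2(N-1)\int_U\varphi\de x'\\
-C\int_U\varphi\,\varepsilon\de x'-C\int_{Q\cap\{u\notin D_\pb\cup D_\pt\}}|\partial_1\varphi|\de x .
\end{multline}
\end{lemma}

\begin{proof}
Orient $\nu_u$ so that $(\nu_u)_d\ge0$, and classify the points of $J_u\cap Q$ according to the triple $(u^+,u^-,\nu_u)$. Let $\mathfrak m=\pi_\#(\err\,\hd\llcorner(J_u\cap Q))$. For a.e.\ $x'\in U$, consider the slice $\{x'\}\times(y_0,y_1)$. Let $n(x')$ be the number of its irregular points and $k(x')$ the number of its regular points. Let $F(x')$ and $\Gamma(x')$ be the sums of $F_\sigma$ and of $\gamma_\sigma$ over the regular points. By \eqref{eq:area}, $n\Lb^{d-1}\le\mathfrak m$.

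\emph{Step 1 (Evolution of the thicknesses).} For $i\in Z^\circ$ set
\[
\theta_i(x')=\int_{y_0}^{y_1}\zeta'(u_1)\chi_i(u_d)\de x_d .
\]
Apply \eqref{eq:div} to $G_{i1}$ and integrate in $x_d$. For a.e.\ $y_0,y_1$ this gives
\[
D_1\theta_i=\pi_\#\big(\operatorname{div}(G_{i1}(u))\llcorner Q\big)-\big[\zeta(u_1)\chi_i'(u_d)\big]_{x_d=y_0}^{x_d=y_1}\,\Lb^{d-1}.
\]
The last term is bounded, and it vanishes when both values of $u$ lie in cells. So this term and the absolutely continuous part of the divergence contribute at most $C\varepsilon\Lb^{d-1}$.

The jump part of the divergence has density $\Xi_{i1}$. For $i\in Z^\circ$ it vanishes at neutral points, and it is at most $C\err$ in modulus at irregular points. At regular points of type $\sigma$ it differs from $(F_\sigma)_i(\nu_u)_d$ by at most $\err$, see \eqref{eq:cells}. With \eqref{eq:area} we conclude that
\begin{equation}\label{eq:evol}
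\big|D_1\theta-F\Lb^{d-1}\big|\le C\big(\mathfrak m+\varepsilon\Lb^{d-1}\big).
\end{equation}

\emph{Step 2 (Good and bad slices).} Call a slice \emph{good} if $n=0$ and $\varepsilon<\frac1{12}$, and \emph{bad} otherwise. On any slice, the bounded function $\varrho(u_d)$ jumps by at least $1$ at regular points, by at least $0$ at neutral points, and by at least $-C$ at irregular points. Its remaining variation is at most $C\varepsilon$. Hence $k\le C(1+n+\varepsilon)$, and
\begin{equation}\label{eq:bad}
|F|+|\Gamma|\le C(n+\varepsilon)\qquad\text{on bad slices.}
\end{equation}

A good slice is divided by $J_u$ into finitely many intervals. On each of them, $u_d$ oscillates by less than $\frac1{12}$, and its limits at the two ends are within $\frac14$ of elements of $Z$. So both limits correspond to the same phase $i$, and $|u_d-i|<\frac13$ on the interval. The phases begin with $\pb$ and end with $\pt$. Each change of phase follows a type or goes directly from $\pb$ to $\pt$, and in particular increases the phase. There are thus two possibilities:
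\begin{itemize}
\item only $\pb$ and $\pt$ occur, and $\theta=F=0$, $\Gamma=0$;
\item the phases form a stack $\omega$, and $F=F_\omega$, $\Gamma=\gamma_\omega$. Since $\zeta'>0$, the vector $\theta$ lies in the relative interior of $K_\omega$.
\end{itemize}
By Lemma \ref{le:pot}, in both cases
\begin{equation}\label{eq:good}
V(\theta+tF)\le V(\theta)+t\Gamma\qquad\text{on good slices, for small }t>0 .
\end{equation}

\emph{Step 3 (Calibration).} By \eqref{eq:evol}, $\theta$ is of bounded variation on a.e.\ line parallel to $e_1$, and so is $V\circ\theta$. On such a line, the singular part of the derivative of $V\circ\theta$ is bounded by $C$ times that of $\theta$. At a.e.\ point both functions are differentiable, with derivatives $(V\circ\theta)'$ and $\theta'$. On good slices, \eqref{eq:good} gives $(V\circ\theta)'\le\Gamma+C|\theta'-F|$. On bad slices, \eqref{eq:bad} gives
\[
(V\circ\theta)'\le C|\theta'|\le\Gamma+C|\theta'-F|+C(n+\varepsilon).
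\]
Integrating over the lines and using \eqref{eq:evol}, we obtain
\begin{equation}\label{eq:calib}
D_1(V\circ\theta)\le\Gamma\Lb^{d-1}+M_0\big(\mathfrak m+\varepsilon\Lb^{d-1}\big).
\end{equation}
The constant $M_0\ge1$ is effective and independent of $M$, because $g$ has played no role so far. We choose $M_*$ so that Lemma \ref{le:point} applies with this $M_0$. Then \eqref{eq:area} and \eqref{eq:calib} yield
\begin{align*}
\int_{J_u\cap Q}\varphi\,(g-\Lambda)\de\hd&\ge\int_U\varphi\,\Gamma\de x'+M_0\int_U\varphi\de\mathfrak m\\
&\ge-\int_U\partial_1\varphi\,V(\theta)\de x'-M_0\int_U\varphi\,\varepsilon\de x' .
\end{align*}
Here $|V(\theta)|\le C|\theta|\le C\Lb^1(\{x_d\in(y_0,y_1)\colon u\notin D_\pb\cup D_\pt\})$. Finally, on a.e.\ slice the jumps of $\varrho(u_d)$ add up to at least $N-1-C\varepsilon$. By \eqref{eq:area},
\[
\int_{J_u\cap Q}\varphi\,\Lambda\de\hd\ge\int_U\varphi\,\big(2(N-1)-C\varepsilon\big)\de x' .
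\]
Adding the two estimates gives \eqref{eq:key}.
\end{proof}

\subsection{Lower semicontinuity}

\begin{proof}[Proof of Lemma \ref{le:unsol}]
Let $\mu_h=g(u_h^+,u_h^-,\nu_{u_h})\hd\llcorner(J_{u_h}\cap A)$. We may assume that the lower limit of $\mu_h(A)$ is a finite limit, that $\mu_h\to\mu$ weakly$^*$ in $A$, and that $|e(u_h)|\rightharpoonup f$ in $L^p(A)$. Let $\bar g$ be the density of $\mu$ with respect to $\hd\llcorner(J_u\cap A)$. It suffices to show that $\bar g\ge g(u^+,u^-,\nu_u)$ at $\hd$-a.e.\ point of $J_u\cap A$.

\emph{Step 1 (The convex part).} Let $G\in\mathcal G$ satisfy $(G(a)-G(b))\cdot\nu\le g_0(a,b,\nu)$ everywhere. By \eqref{eq:div}, $\operatorname{div}(G(u_h))\le\mu_h+\|\nabla G\|_\infty|e(u_h)|\Lb^d$ in $A$. In the limit,
\[
\operatorname{div}(G(u))\le\mu+\|\nabla G\|_\infty f\Lb^d .
\]
Using \eqref{eq:div} again, we get $\bar g\ge(G(u^+)-G(u^-))\cdot\nu_u$ a.e.\ on $J_u\cap A$.

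The function $\Lambda+\psi(\Xi)$ is a finite maximum of expressions $(G(a)-G(b))\cdot\nu$ with $G\in\mathcal G$. We apply Lemma \ref{le:sup} to $M\delta$ and to the constant $\frac12$. It follows that on $\{a\ne b\}$ the density $g_0$ is a supremum of such expressions, each bounded by $g_0$ everywhere. By continuity, countably many of them suffice. Hence $\bar g\ge g_0(u^+,u^-,\nu_u)$ a.e.

\emph{Step 2 (The pair $\pb$, $\pt$).} In view of \eqref{eq:g}, it remains to prove that $\bar g(x_0)\ge2(N-1)\nu_d$ at a.e.\ $x_0\in J_u\cap A$ for which $u^-(x_0)\in D_\pb$, $u^+(x_0)\in D_\pt$, and $\nu=\nu_u(x_0)$ has $\nu_d>0$. Translate $x_0$ to the origin, put $H=|\nu|_1/\nu_d$, and let $Q_r=(-r,r)^{d-1}\times(-2Hr,2Hr)$. Since $J_u$ is rectifiable and has finite measure, we may assume that, as $r\to0$,
\begin{equation}\label{eq:blow}
\mu(\overline{Q_r})=\bar g(x_0)\frac{(2r)^{d-1}}{\nu_d}+o(r^{d-1}),\qquad\int_{Q_r}f\de x=o(r^{d-1}).
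\end{equation}
Let $X_{h,r}$ be the set of $x\in Q_r$ at which either $x\cdot\nu>0$ and $u_h\notin D_\pt$, or $x\cdot\nu<0$ and $u_h\notin D_\pb$. The cells are open, $x_0$ is a jump point of $u$, and $u_h\to u$ in measure. Therefore
\begin{equation}\label{eq:X}
\limsup_{h\to\infty}\Lb^d(X_{h,r})=o(r^d).
\end{equation}

Fix $\varphi_0\in C_c^1((-1,1)^{d-1};[0,1])$. Apply \eqref{eq:key} to $u_h$ with $\varphi=\varphi_0(\cdot/r)$, and average over $y_0\in(-2Hr,-Hr)$ and $y_1\in(Hr,2Hr)$. On these levels $x\cdot\nu$ is negative and positive, respectively. As $g\ge0$, we find
\[
\mu_h(Q_r)\ge2(N-1)r^{d-1}\int\varphi_0\de x'-C\int_{Q_r}|e(u_h)|\de x-\frac{C}{r}\big(1+\|\nabla\varphi_0\|_\infty\big)\Lb^d(X_{h,r}).
\]
Let $h\to\infty$, divide by $r^{d-1}$, and let $r\to0$. By \eqref{eq:blow} and \eqref{eq:X},
\[
2^{d-1}\bar g(x_0)\ge2(N-1)\nu_d\int\varphi_0\de x' .
\]
Letting $\varphi_0$ increase to $1$ completes the proof.
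\end{proof}

\section{Partitions and the $GSBV^p$ case}\label{sec:part}

\begin{proof}[Proof of Theorem \ref{th:part}]
Consider instances with $n_0$ pairs, and let $N_0=32n_0+26$. Let $g$ be the density of Theorem \ref{th:main}. By \eqref{eq:cells} and \eqref{eq:g}, the functions $g(ie_d,je_d,\cdot)$ form a polyhedral density on $N_0$ phases, computable from $\PP$. By Lemmas \ref{le:sol} and \ref{le:unsol}, its energy is lower semicontinuous on Caccioppoli partitions if and only if $\PP$ has no solution. For such densities, lower semicontinuity is equivalent to $BV$-ellipticity, see \cite{AB} and \cite[Section 5.3]{AFP}.

For scalar functions, take the density $g(ae_d,be_d,\nu)$ with $a,b\in\R$. If $v\in GSBV^p(\Omega;\R)$, then $u=ve_d$ belongs to $GSBD^p(\Omega)$, with $J_u=J_v$ and $|e(u)|\le|\nabla v|$. If $\PP$ has no solution, Lemma \ref{le:unsol} applies to the surface term, and Ambrosio's theorem \cite[Theorem 4.36]{AFP} applies to the bulk term. If $\PP$ has a solution, the sequence of Lemma \ref{le:sol} violates lower semicontinuity.
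\end{proof}

\section{Joint convexity}\label{sec:jc}

A linear calibration sees only the total lengths of the various types. It therefore cannot tell a pattern from an average of pieces of different patterns. This observation gives the counterexample.

\begin{proof}[Proof of Theorem \ref{th:jc}]
Let $\PP$ consist of the single pair $(w_1^1,w_1^2)=(2,22)$, so that $m=3$ and $N=58$. Comparing lengths shows that there is no solution. Hence $\F_g$ is lower semicontinuous, and the restriction of $g$ to the values $ie_d$ is $BV$-elliptic. We shall find $\tau\ge0$ and $T>0$ with
\begin{equation}\label{eq:fake}
\sum\nolimits_\sigma\tau_\sigma\xi_\sigma=T(\be_\pt-\be_\pb)\otimes(0,1),\qquad\sum\nolimits_\sigma\tau_\sigma\gamma_\sigma<0 .
\end{equation}
Suppose that \eqref{eq:jc} held on these values. The first relation would give
\[
T\,g(Ne_d,e_d,e_d)\le\sum\nolimits_\sigma\tau_\sigma\,g(\sigma^+e_d,\sigma^-e_d,n_\sigma),
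\]
because each $G_h$ satisfies the corresponding linear identity. By \eqref{eq:values} and the second relation, the right-hand side is less than $2(N-1)T$, a contradiction.

To find $\tau$, cut the pattern of Section \ref{sec:sol} along the right side of $\Delta_1$, assigning this side to the right part. The right part is defined for any $K\ge1$ and any heights $z\in(0,1)^3$ on the cut. Let $\tau(z,K)$ be its vector of horizontal lengths, and $R_K(z)$ its final reward. Then $\sum_\sigma\tau_\sigma(z,K)\gamma_\sigma=-R_K(z)$.

In $\sum_\sigma\tau_\sigma(z,K)\xi_\sigma$, only the rows of $\pb$, $\pt$, and $(\lqq_0,S)$ can be nonzero, since all other phases occupy closed polygons. The rows of $(\lqq_0,S)$ are determined by the lengths of the pieces of the cut. On the chamber $\mathcal Z=\{1>z_1>z_2>z_3>0\}$ these lengths are affine in $z$. Thus
\[
\sum\nolimits_\sigma\tau_\sigma(z,K)\xi_\sigma=\xi^0(z)+2K(\be_\pt-\be_\pb)\otimes(0,1)\qquad\text{for }z\in\mathcal Z,
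\]
where $\xi^0$ is affine and independent of $K$.

Now take the left part whose three lines leave $\Delta_0$ at height $\frac9{10}$, which corresponds to the initial heights $(0.8,0.7,0.6)$. Let $\tau^0$ be its vector of horizontal lengths; it carries no cost. Its lines reach the cut at $z=\frac9{10}(\frac1{11},\frac1{12},\frac1{13})\in\mathcal Z$. By \eqref{eq:lens},
\[
\sum\nolimits_\sigma\tau^0_\sigma\xi_\sigma+\xi^0(z)=4(\be_\pt-\be_\pb)\otimes(0,1).
\]
Let $z'=(0.21,0.1,0.05)\in\mathcal Z$, and write $z=\epsilon z'+(1-\epsilon)z''$ with $\epsilon>0$ so small that $z''\in\mathcal Z$. One application of \eqref{eq:prepend} sends both $z'_1$ and $z'_2$ to $0.221$, so $R_1(z')>0$. The iterates of $z''$ converge to $(\frac29,\frac29,\frac89)$, so $R_K(z'')\to0$ as $K\to\infty$. Put
\[
\tau=\tau^0+\epsilon\,\tau(z',1)+(1-\epsilon)\,\tau(z'',K).
\]
This vector satisfies the first relation in \eqref{eq:fake} with $T=4+2\epsilon+2(1-\epsilon)K$. Its cost is $-\epsilon R_1(z')-(1-\epsilon)R_K(z'')$, which is negative for large $K$.
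\end{proof}

\end{document}
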